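\documentclass[11pt,leqno]{amsproc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\RE}{Re}
\def\R{\mathbf R}\def\eps{\varepsilon}\def\les{\lesssim}\def\p{\partial}
\def\w{\mathfrak w}\def\fe{\mathfrak e}\def\fa{\mathfrak a}
\def\bO{\mathbf O}\def\bu{\mathbf u}\def\bX{\mathbf X}
\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cP{\mathcal P}\def\cL{\mathcal L}
\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\sE{\mathsf E}\def\sT{\mathsf T}\def\sS{\mathsf S}\def\sD{\mathsf D}
\def\sk{\mathsf k}\def\sq{\mathsf q}
\def\jb#1{\langle #1\rangle}
\numberwithin{equation}{section}

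\title[Large gravity water waves near the scaling regularity]{Hadamard well-posedness of large gravity water waves over general bottoms, near the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study gravity water waves with a $d$-dimensional free surface, for data of any size and over an arbitrary bottom. The surface is taken in $H^{s+1/2}$ and the trace of the velocity in $H^s$. We prove that the flow of regular solutions extends to a strongly continuous flow in the whole subcritical range $s>\frac{d+1}2$ if $d\ge3$, for $s>\frac{3+\sqrt{89}}8=1.554\ldots$ if $d=2$, and for $s>\frac{23}{20}$ if $d=1$. In the physical case $d=2$ the range is new even for small waves in infinite depth.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the local Cauchy problem for rough gravity water waves. Regularity is measured by the index $s$ for which the free surface lies in $H^{s+\frac12}(\R^d)$ and the trace of the velocity in $H^s(\R^d)$. The index left invariant by scaling is
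\[
s_c=\frac{d+1}2 .
\]
For large data and general bottoms, Alazard--Burq--Zuily \cite{ABZ} constructed solutions when $s>s_c+\frac12$, and Nguyen \cite{Ng} proved that they depend continuously on the data in the strong topology. Strichartz estimates lowered the threshold for existence and uniqueness, first in \cite{ABZ2} and then in the work of Ai \cite{Ai1,Ai2}, who reached $s>s_c+\frac38$ for $d=1$ and $s>s_c+\frac3{10}$ for $d\ge2$.

More is known in infinite depth when a scale invariant norm of the data is small. Ai--Ifrim--Tataru \cite{AIT} obtained $s\ge s_c+\frac14$ for $d=1$. Very recently, Ifrim--Pineau--Tataru \cite{IPT} obtained $s\ge s_c+\frac1{12}$ for $d=2$, $s>s_c$ for $d=3$, and the critical Besov space for $d\ge4$; their solutions are global.

We assume neither smallness nor anything on the regularity of the bottom. We prove Hadamard well-posedness for all $s>s_c$ when $d\ge3$. When $d=2$ we also replace $\frac1{12}=0.083\ldots$ by $0.054\ldots$, and when $d=1$ we replace $\frac14$ by $\frac3{20}$.

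\subsection{Assumptions on the domain}
As in \cite{ABZ,Ng}, the fluid fills a connected set $\Omega=\{(x,y)\in\mathcal O:y<\eta(x)\}$, where the container $\mathcal O\subset\R^d\times\R$ is open and fixed. Our only requirement is that $\mathcal O$ contain a strip around the surface $\Sigma=\{y=\eta\}$:
\begin{equation}\label{strip}
\{(x,y):|y-\eta(x)|<h\}\subset\mathcal O .
\end{equation}
Infinite depth is allowed. Let $H^{1,0}$ be the space of functions with gradient in $L^2(\Omega)$ which vanish on $\Sigma$. For $f\in H^{1/2}$, let $\cH f$ be the variational harmonic extension of \cite[Section 3]{ABZ}: its trace on $\Sigma$ is $f$, and $\int_\Omega\nabla\cH f\cdot\nabla\varphi=0$ for all $\varphi\in H^{1,0}$.

\subsection{The equations}
The velocity is $v=\nabla\phi$ with $\phi=\cH\psi$. Its trace on $\Sigma$ is $(V,B)\in\R^d\times\R$, so that $\nabla\psi=V+B\nabla\eta$. With $G(\eta)\psi=B-V\cdot\nabla\eta$, the state $\bu=(\eta,\psi)$ solves the Zakharov/Craig--Sulem system
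\begin{equation}\label{ww}
\p_t\bu=\mathcal F(\bu):=\Big(G(\eta)\psi,\ -g\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2\Big).
\end{equation}
The pressure and the Taylor coefficient are functions of the state:
\[
P=\cH\big(g\eta+\tfrac12(|V|^2+B^2)\big)-\tfrac12|v|^2-gy,\qquad a=-\p_yP|_\Sigma .
\]

\subsection{Main result}
\begin{nota}
We write $U=(\eta,\psi,V,B)$ and $Z^s=H^{s+\frac12}\times H^{s+\frac12}\times H^s\times H^s$. We put
\[
s_1=\frac{23}{20},\qquad s_2=\frac{3+\sqrt{89}}8,\qquad s_d=\frac{d+1}2\quad(d\ge3).
\]
Given $R_0,h,a_*>0$, let $\mathcal D$ be the set of data $\bu^0$ such that
\begin{enumerate}
\item[H1:] $\|U^0\|_{Z^s}<R_0$,
\item[H2:] \eqref{strip} holds with a width larger than $h$,
\item[H3:] $\inf a>a_*$.
\end{enumerate}
\end{nota}

\begin{theo}\label{main}
Let $d\ge1$ and $s>s_d$. There exist $T>0$, depending only on $d,s,g,R_0,h,a_*$, and a map which assigns to each $\bu^0\in\mathcal D$ a solution of \eqref{ww} with datum $\bu^0$, such that the following hold.
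\begin{enumerate}
\item $U\in C^0([0,T],Z^s)$. On $[0,T]$, \eqref{strip} holds with $h/2$, and $a\ge a_*/2$.
\item If $\bu^0_j,\bu^0\in\mathcal D$ and $U^0_j\to U^0$ in $Z^s$, then $U_j\to U$ in $C^0([0,T],Z^s)$.
\item The data with $U^0\in Z^{s+1}$ are dense in $\mathcal D$. For them $U\in C^0([0,T],Z^{s+1})$, and $U$ is the unique solution given by \cite[Theorem 1.2]{ABZ}.
\end{enumerate}
In particular, this map is the only continuous extension of the flow of regular solutions.
\end{theo}

\begin{rema}
As in \cite{AIT,IPT}, rough solutions are unique as limits of regular ones. For $s>1+\frac d2$ the theorem contains that of \cite{Ng}. We do not treat the endpoints, and we do not claim that $s_1$ and $s_2$ are optimal. In particular, we leave open the range $\frac32<s\le s_2$ for $d=2$.
\end{rema}

\subsection{On the proof}
There are four steps.
\begin{enumerate}
\item We add the frequencies of the datum one at a time by a continuous scheme of Nash's type \cite{Nash}. Only the linearized equation then has to be estimated.
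\item Along the scheme we move the coordinates on the surface, so that the advection field and the variation of the Taylor coefficient become quadratic. Coordinates with this property were found by Wu \cite{Wu} for small waves in deep water. They are akin to the mean Lagrangian coordinates of \cite{AM}.
\item Normal forms remove the quadratic terms. The errors are balanced in the sense of \cite{AIT}. We bound them pointwise by a Muckenhoupt weight, and elliptic estimates with such weights need neither small slopes nor a regular bottom.
\item The weight is controlled by interaction Morawetz inequalities and a Whitney decomposition as in \cite{TVV}.
\end{enumerate}
The use of Morawetz bilinear estimates in quasilinear problems is due to Ifrim--Tataru \cite{IT} and Ifrim--Pineau--Tataru \cite{IPT2}, and it was combined with normal forms for water waves in \cite{IPT}. Our gain for $d=2$ comes from Lemma \ref{L4}: a long wave shifts the frequencies of two nearby short waves by almost the same amount, so we localize only the difference of their frequencies at small scales.

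\section{A weighted symbolic calculus}

\begin{nota}
Fix a smooth radial $\varphi_0$ with $1_{|\xi|\le1}\le\varphi_0\le1_{|\xi|\le2}$ and set $S_\lambda=\varphi_0(D/\lambda)$. The dyadic blocks are $\Delta_1=S_1$ and $\Delta_\lambda=S_\lambda-S_{\lambda/2}$. We write $f_\lambda=\Delta_\lambda f$ and $f_{\ll\lambda}=S_{\lambda/64}f$, and $\tilde\Delta_\lambda$ denotes a cut-off to a suitably enlarged annulus. Norms without subscript are $L^2$ norms in space, and $\|f\|_{j,M}=\|\jb{D/M}^jf\|$.
\end{nota}

\begin{defi}
1. A continuous function $\w>0$ on $\R^d$ is a \emph{weight} if its mean over every ball centered at $x$ is $\les\w(x)$. This is the $A_1$ condition.

2. An \emph{averaging operator} is the convolution with $\lambda^d\jb{\lambda x}^{-d-2}$, for some $\lambda\ge1$. We write $\sT=\bO(\w_1\cdots\w_j)$ if the kernel of $\sT$ is dominated, up to a constant, by a convex combination of products of boundedly many averaging operators and of the multiplications by $\w_1,\dots,\w_j$, in any order.
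\end{defi}

Constants and the functions $\jb{\nu\,\cdot}^{\eps-d}*|f|^2$, $0<\eps<1$, are weights. Sums, geometric means and bi-Lipschitz images of weights are weights. An averaging operator maps a weight $\w$ to $O(\w)$. By Cauchy--Schwarz and duality it is therefore bounded on $L^2(\w^{\pm1}dx)$. Hence, if $\w^2$ is a weight,
\begin{equation}\label{map}
\begin{aligned}
\sT=\bO(\w)&\ \Longrightarrow\ \|\sT u\|\les\|\w u\|,\quad \|\w^{-1}\sT u\|\les\|u\|,\\
\sT=\bO(\w^2)&\ \Longrightarrow\ \|\w^{-1}\sT u\|\les\|\w u\| .
\end{aligned}
\end{equation}
If $|\nabla b|\les\w$ for a weight $\w$, the pointwise Poincar\'e inequality gives
\begin{equation}\label{poinc}
|b(x)-b(x')|\les|x-x'|(\w(x)+\w(x')),\qquad [b\cdot\nabla,m(D/\lambda)]=\bO(\w)\quad(m\in C_0^\infty).
\end{equation}

\begin{defi}
An \emph{envelope} is a family $(e_\lambda)_{\lambda\ge1}$ such that the $e_\lambda^2$ are weights uniformly in $\lambda$, $e_1\approx1$, $\lambda^\eps e_\lambda$ is nonincreasing and $\lambda^{\frac12-\eps}e_\lambda$ is nondecreasing. A function $c$ is \emph{controlled} by $e$ if $|c_\lambda|\les e_\lambda$ for all $\lambda$.
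\end{defi}

Thus $\lambda^{-1/2}\les e_\lambda\les\lambda^{-\eps}$. If $c$ is controlled, splitting it at frequency $\min(\sigma,|x-x'|^{-1})$ gives
\begin{equation}\label{mod}
|c_{\ll\lambda}(x)-c_{\ll\lambda'}(x')|\les\jb{\sigma(x-x')}^{\frac12}\big(e_\sigma(x)+e_\sigma(x')\big),\qquad\sigma\les\lambda,\lambda'\le\infty .
\end{equation}
Conversely, a bounded $c$ satisfying \eqref{mod} with $\lambda=\lambda'=\infty$ is controlled. So control is preserved by smooth functions and by bi-Lipschitz changes of variables.

A symbol $m(c,\xi)$ has \emph{size $\mathsf m$ at frequency $\lambda$} if it is supported in $|\xi|\sim\lambda$ and $|\p_c^\alpha\p_\xi^\beta m|\les\mathsf m\lambda^{-|\beta|}$. Symbols $m(c,\zeta,\xi)$ of size $\mathsf m$ at frequencies $(\nu,\mu)$ are defined likewise, and we put
\[
\Op_\lambda(m;\Theta)u(x)=(2\pi)^{-2d}\iint e^{ix\cdot(\zeta+\xi)}m(c_{\ll\lambda}(x),\zeta,\xi)\hat\Theta(\zeta)\hat u(\xi)\,d\zeta d\xi .
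\]
Fourier series reduce all such symbols to rapidly convergent sums of products $F(c)m_1(\zeta)m_2(\xi)$. A homogeneous symbol acting at frequency $\lambda$ is understood to be cut off to a large annulus. Symbols need only be defined near the range of $c$, provided $\lambda$ exceeds a constant $\lambda_0$.

\begin{lemm}\label{freeze}
Let $c$ be controlled by $e$. Let $\sT$ be a product of multipliers of size $1$ at frequency $\lambda$ and of functions $F(c)$ or $F(c_{\ll\mu})$, $\mu\sim\lambda$. Assume that the rightmost factor is a multiplier and that each $F(c)$ has a multiplier on its left. If $m$ is the product of the symbols, then
\[
\sT=m(c_{\ll\lambda},D)+\sum_{1<\nu\les\lambda}\Op_\lambda(m_\nu;c_\nu)+\bO(e_\lambda^2)=m(c_{\ll\lambda},D)+\bO(e_\lambda),
\]
where $m_\nu$ has size $\nu/\lambda$ at frequencies $(\nu,\lambda)$.
\end{lemm}

\begin{proof}
In $\sT u(x)$, expand each coefficient around $c_0=c_{\ll\lambda}(x)$. By \eqref{mod} and the rapid decay of the kernels, the terms of second order are $\bO(e_\lambda^2)$. A term of first order is a function of $c_0$ times
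\[
m'(D)(c^*-c_{\ll\lambda})m''(D)+[m'(D),c_{\ll\lambda}]m''(D),\qquad c^*\in\{c,c_{\ll\mu}\}.
\]
Only blocks $c_\nu$ with $\nu\sim\lambda$ contribute to the first operator. In the second, $c_\nu$ comes with the symbol $(m'(\xi+\zeta)-m'(\xi))m''(\xi)$, and the block $\nu=1$ gives $\bO(\lambda^{-1})\subset\bO(e_\lambda^2)$. Finally, $\sum_{\nu\les\lambda}\nu e_\nu\les\lambda e_\lambda$.
\end{proof}

We call this argument \emph{freezing}. It applies also when several frequencies occur. By \eqref{mod}, replacing a coefficient by its value at the output point then costs a factor $e_\sigma$, where $\sigma$ is the least of the two truncation frequencies and of the scales of the multipliers to its left.

\section{Proof of Theorem \ref{main}}

Fix $\delta$ with $s_d-s_c<\delta<\min(s-s_c,\frac15)$. We then choose, in this order, small numbers $\eps,\eps_1$, large numbers $n,k,N_1,\ell,N_0$, and a small time $T$. Implicit constants never depend on $N_0$ or $T$. In exponents and in numbers of derivatives, $C$ depends only on $d,\delta,\eps$.

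\begin{nota}
For $M\ge2$ we write $f=O_M(\w)$ if $|\p^\alpha f|\les M^{|\alpha|}\w$ for $|\alpha|\le k-C$, up to a power of $\log M$. For functions on $\Omega$ this is required in a strip under $\Sigma$, which may shrink a bounded number of times. For pairs, $(w,r)=O_M(\w)$ means that $Mw$ and $M^{3/2}r$ are $O_M(\w)$. We put $M^+=M^{1+\eps_1}$ and $S^+=S_{M^+}$.
\end{nota}

A smooth multiplier of order $j\in\{0,1\}$ maps $O_M(\w)$ to $O_M(M^j\w)$. If $\nabla F=O_M(Me_M)$, $f=O_M(\w)$ and $\w^2$ is a weight, then
\begin{equation}\label{comm}
[m(D),F]m'(D)f=O_M(Me_M\w),\qquad [S^+,F]f=O_M(e_M\w),
\end{equation}
when $(m,m')$ have orders $(1,0)$ or $(0,1)$. For the orders $(1,0)$, decompose $m$ dyadically, use \eqref{poinc}, and integrate by parts in the blocks above $M$. The other case follows from $[m,F]m'=[mm',F]-m[m',F]$.

\subsection{Approximation of the Dirichlet--Neumann operator}
Let $\bX=(X,\eta\circ X)$ parametrize $\Sigma$, where $X$ is bi-Lipschitz and $J=\det\nabla X>0$. Assume that $c=\nabla\bX$ is controlled by $e$. Let $\mathbf j$ be the vertical unit vector. In the coordinates $(x,z)\mapsto\bX(x)+z\mathbf j$ the Laplace equation reads $\dv(A\nabla\,\cdot)=0$, where $A=A(c(x))$ is symmetric and uniformly elliptic. We set
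\[
\cG(f\circ X)=J\,(G(\eta)f)\circ X .
\]
For constant $c$ the decaying solutions are $\exp(ix\cdot\xi+z\kappa(c,\xi))$, with $\RE\kappa\gtrsim|\xi|$. Let $\sk(c,\xi)$ be the symbol of their physical gradient and $\Lambda(c,\xi)$ that of $\cG$. Then $\Lambda^2$ is a positive definite quadratic form in $\xi$. For $X=\mathrm{id}$,
\begin{equation}\label{alg}
\sk=(\sk',\kappa),\qquad\sk'=i\xi-\kappa\nabla\eta,\qquad\sk\cdot(-\nabla\eta,1)=\Lambda,\qquad i\xi\cdot\sk'=-\kappa\Lambda .
\end{equation}
The last identity expresses $\sk\cdot\sk=0$.

Let $\chi(z)$ be a cut-off to the strip, equal to $1$ near $z=0$. For $f$ with spectrum in that of $\Delta_\lambda$, define
\[
\sE_\lambda f=\chi(z)\tilde\Delta_\lambda\exp\big(z\kappa(c_{\ll\lambda},D)\big)f\quad(\lambda\ge\lambda_0),\qquad\sE_\lambda f=\chi(z)f\quad(\lambda<\lambda_0),
\]
where the exponential is taken at the level of symbols. Then $\mathcal E_\lambda f=\sE_\lambda f-\cH f$ belongs to $H^{1,0}$, and $\int_\Omega\nabla\mathcal E_\lambda f\cdot\nabla\varphi=\iint R_\lambda f\cdot\nabla\varphi\,dxdz$ for $\varphi\in H^{1,0}$, with
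\begin{equation}\label{Rdef}
R_\lambda f=(A-A_{\ll\lambda})\nabla\sE_\lambda f+\mathbf j\int_{-\infty}^z\dv(A_{\ll\lambda}\nabla\sE_\lambda f)\,dz' .
\end{equation}
For constant $c$ only exponentially small terms involving $\chi'$ survive. Freezing therefore gives
\begin{equation}\label{Rest}
R_\lambda(z)=\lambda\jb{\lambda z}^{-2}\bO(e_\lambda),\qquad\|\nabla\mathcal E_\lambda f\|_{L^2(\Omega)}\les\lambda^{\frac12}\|e_\lambda f\| .
\end{equation}
Suppose moreover that
\begin{equation}\label{smooth}
|\p^\alpha c|\les M^{|\alpha|}e_M\qquad(1\le|\alpha|\le j).
\end{equation}
Then each of the first $j$ derivatives of $R_\lambda f$ costs a factor $\max(\lambda,M)$. Differentiating the equation in $x$ shows that the same holds for tangential derivatives of $\nabla\mathcal E_\lambda f$ in $L^2$ of the strip. The same argument and the trace inequality give
\begin{equation}\label{L2ell}
\|\nabla\cH f|_\Sigma\|_{j-1,M}\les M^{\frac12}\|\jb D^{\frac12}f\|_{j,M}.
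\end{equation}

\begin{lemm}\label{ell}
Assume \eqref{smooth} with $j=k-C$. Let $\Xi|_\Sigma=f$ and $\int\nabla\Xi\cdot\nabla\varphi=\int F\cdot\nabla\varphi+F_0\varphi$ for all $\varphi\in H^{1,0}$, where $F_0$ is supported in the strip, away from $\Sigma$. Let $f=O_M(\w/M)$, and $F=O_M(\w')$ near $\Sigma$, for two weights with
\[
\w'\gtrsim\|f\|_{H^{1/2}}+\|(F,F_0)\|_{L^2(\Omega)}.
\]
Then $\nabla\Xi=O_M(\w+\w')$. If $\w^2$ is a weight, then also
\[
\nabla\Xi|_\Sigma=\sk(c,D)f+O_M(e_M\w+\w'),
\]
where $\sk$ may be modified for $|\xi|\le2$ to make it smooth.
\end{lemm}

\begin{proof}
Subtract $\sum_\lambda\sE_\lambda f_\lambda$ from $\Xi$. Its gradient is $O_M(\w)$. We have $\lambda e_\lambda\le Me_M$ for $\lambda\le M$, and $f_\lambda$ decays for $\lambda>M$. Hence both $\sum R_\lambda f_\lambda$ and the difference between the trace of this gradient and $\sk(c,D)f$ are $O_M(\w)$, and they are $O_M(e_M\w)$ when $\w^2$ is a weight. Also $\|\sum R_\lambda f_\lambda\|_{L^2}\les\|f\|_{H^{1/2}}$. We are thus reduced to $f=0$.

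Since $A\in C^\eps$, solutions of the homogeneous equation vanishing on $z=0$ satisfy the Lipschitz estimate on small balls intersected with $\{z<0\}$: the supremum of the gradient on a ball is bounded by its quadratic mean on the double ball \cite[Section 8.11]{GT}.

Fix a point $(x,z)$ near $\Sigma$. Split $F$ into a piece within distance $8/M$ of this point, $O(\log M)$ pieces on dyadic annuli, and a piece at distance $\gtrsim1$, to which we join $F_0$. Solve for each piece in $H^{1,0}$.
\begin{itemize}
\item The last piece contributes $O(\|(F,F_0)\|_{L^2})$ to $\nabla\Xi$ near $(x,z)$.
\item For an annulus, apply the Lipschitz estimate to the solution and then, by duality, to the adjoint problem. The contribution is bounded by the mean of $|F|$ on the annulus, hence by $\w'(x)$.
\item On the first ball, Sobolev's inequality at scale $1/M$ bounds $F$ and its rescaled derivatives by $\w'(x)$, and we use the energy estimate.
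\end{itemize}
So the quadratic mean of $\nabla\Xi$ on the ball of radius $1/M$ is $O(\w'(x))$, up to logarithms. Schauder estimates on that ball finish the proof.
\end{proof}

\subsection{A family of approximate solutions}
The \emph{good components} of a variation $(\dot\eta,\dot\psi)$ of the state are $(w,r)=(\dot\eta,\dot\psi-B\dot\eta)$. Differentiating the variational problem gives $\dot\phi=\cH r$, and the variation of $G(\eta)\psi$ is $G(\eta)r-\dv(Vw)$; see \cite{La,ABZ3}. For a time-dependent state we put $D_t=\p_t+V\cdot\nabla$ and
\[
L(w,r)=\big(\p_tw+\dv(Vw)-G(\eta)r,\ D_tr+aw\big).
\]
Let $\cP=(p,q)$ be the good components of $\p_t\bu-\mathcal F(\bu)$. Then $\p_t\phi+\frac12|v|^2+gy=\cH q-P$. With $\mathsf v=(V,B)$ it follows that, on $\Sigma$,
\begin{equation}\label{dyn}
D_t\eta=B+p,\qquad D_t\mathsf v=-\nabla P-g\mathbf j+\nabla\cH q+p\,\p_yv .
\end{equation}
If the state depends on a parameter $\tau$ and $\p_\tau\bu$ has good components $\tilde W=(\tilde w,\tilde r)$, the same identity gives
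\begin{equation}\label{dP}
\p_\tau\cP=L\tilde W+\mathcal Q,\qquad\mathcal Q=(0,\ \tilde w\,\p_y\cH q-p\,\p_y\cH\tilde r).
\end{equation}
Our families are indexed by a frequency, called the \emph{level}, and $\tau$ is its logarithm. We take $N_1$ so large that $|S_M\eta^0-\eta^0|<h/8$ for $M\ge N_1$.

\begin{lemm}\label{data}
Let $\bu^0\in\mathcal D$ with $U^0\in Z^{s'}$, $s'\in\{s,s+1\}$. Let $W_0^M=(w,r)$ be the good components of $\p_\tau S_M\bu^0$ at the state $S_M\bu^0$. For every $j$,
\[
\|w\|_{j,M}+M^{\frac12}\|r\|_{j,M}\les M^{-s'-\frac12}\mathsf c_M,\qquad\int_N^\infty\mathsf c_M^2\frac{dM}M\les\|1_{|D|\ge N/64}U^0\|_{Z^{s'}}^2 .
\]
\end{lemm}

\begin{proof}
Take $\mathsf c_M=M^{s'}\|1_{|D|\ge M/64}(M^{1/2}\eta^0,V^0,B^0)\|$. With $m(D)=(\p_\tau S_M)\Delta^{-1}\dv$ we have $w=m(D)\nabla\eta^0$ and
\[
r=m(D)\big(V^0+(B^0-B^0_{\ll M})\nabla\eta^0\big)+[m(D),B^0_{\ll M}]\nabla\eta^0+(B^0_{\ll M}-B^M)w .
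\]
The first two terms satisfy the bound, because $|\nabla B^0_{\ll M}|\les M^{1/2}$. It remains to prove $B^M-B^0_{\ll M}=O_M(M^{-1/2-\delta})$. Here $k$ is arbitrary, and we use constant weights.

Suppose that $B^M-B^0_{\ll M}=O_M(M^{-\beta})$ and $\nabla v^M=O_M(M^{1-\beta})$ for some $\beta\le\frac12$. Lemma \ref{ell} gives this for $\beta=-1$. Then $r=O_M(M^{-1-\beta-\delta})$. The $\tau$-derivative of $v^M$ at fixed $(x,z)$ is $\nabla\cH r+w\p_yv^M$, which is $O_M(M^{-\beta-\delta})$ by Lemma \ref{ell}. The same bound holds for $\p_\tau B^0_{\ll M}$. Integrate the nondecreasing bounds from $N_1$ and the decreasing ones from infinity, where $B^M-B^0_{\ll M}$ tends weakly to zero. This replaces $\beta$ by $\beta+\delta$, and finitely many steps conclude.
\end{proof}

For $N_1\le N\le N_0$ put $\bu^N=S_N\bu^0+tS^+\mathcal F(S_N\bu^0)$. For $N\ge N_0$ define $\bu^N$ on $[0,T]$ by
\begin{equation}\label{scheme}
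\p_\tau\bu^N=S^+(w,r+Bw),\qquad LW^N=-nS_N\cP,\qquad W^N|_{t=0}=W_0^N,
\end{equation}
where $W^N=(w,r)$ and $B,L,\cP$ are those of $\bu^N$. Then $\bu^N(0)=S_N\bu^0$, the spectrum of $\bu^N$ lies in $|\xi|\le2N^+$, and
\begin{equation}\label{tW}
\tilde W=(S^+w,\ S^+r+[S^+,B]w)\qquad(N\ge N_0).
\end{equation}
For $N\le N_0$ and small $T$, $\tilde W^N$ is as close to $W_0^N$ as we wish. In that range $\cP$ and $\p_\tau\cP$ are $O(N^{-n})$ in any fixed Sobolev norm, since $(1-S^+)\mathcal F(S_N\bu^0)=O(N^{-\infty})$.

Suppose a state is $C^1$ in time with values in $H^\infty$ and satisfies \eqref{strip} and $\inf a>0$. Then the usual symmetrization and energy estimates \cite{ABZ,La} solve the Cauchy problem for $L$ in $H^\infty$, with locally Lipschitz dependence on the state. Thus \eqref{scheme} is an ordinary differential equation in $\tau$, in a space of band-limited functions in $C^1([0,T],L^2)$.

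At level $N$ we measure a pair $W=(w,r)$ by
\[
\|W\|_{(N)}=\sup_\lambda\|W_{[\lambda]}\|,\qquad W_{[\lambda]}=\varpi_\lambda(\lambda^{-\frac14}w_\lambda,\lambda^{\frac14}r_\lambda),\qquad\varpi_\lambda=\jb{\lambda/N}^k .
\]
Until Section \ref{end} we assume that the family exists up to a level $N_*$, that \eqref{strip} holds with $h/2$ and $a\ge a_*/2$ for $N_0\le M\le N_*$, and that
\begin{equation}\label{boot}
\sup_t\big(\|W^M\|_{(M)}+\|LW^M\|_{(M)}\big)\le M^{-s_c-\frac34-\delta}\qquad(N_0\le M\le N_*).
\end{equation}

\subsection{Choice of coordinates on the surface}
\subsubsection{The coordinates}
For $N_1\le M\le N_*$, Bernstein's inequality gives $|\p^\alpha\tilde w|\les M^{|\alpha|-1-\delta/2}$ for $|\alpha|\le k+10$, and $|\p^\alpha\tilde w|\les(M^+)^{|\alpha|}M^{-1-\delta}$ for all $\alpha$. So $\nabla\eta^M$ is bounded in $C^\eps$, and its derivatives satisfy the corresponding bounds. Using the symbols \eqref{alg}, define
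\[
Y=(Y',Y'')=\Big((1-\varphi_0)\frac\sk\Lambda+\varphi_0\,\mathbf j\Big)(\nabla\eta,D)\tilde w,\qquad\p_\tau X=Y'\circ X,\qquad X^{N_1}=\mathrm{id}.
\]
Since $Y\cdot(-\nabla\eta,1)=\tilde w$, we have $\p_\tau\bX=Y\circ X$. The bound $|\nabla Y|\les M^{-\delta/3}$ is integrable in $\tau$. By Gronwall's lemma the $X^M$ are uniformly bi-Lipschitz, and $|\p^\alpha\nabla X^M|\les M^{|\alpha|}$ for $|\alpha|\le k+2$.

Define $b$ and $\fa$ by $\p_tX+b\cdot\nabla X=V\circ X$ and $\fa=(a\circ X)/J$. In the new coordinates $D_t=\p_t+b\cdot\nabla$. For the unknowns $(J\,w\circ X,r\circ X)$, still called $(w,r)$, the operator $L$ becomes
\begin{equation}\label{Lnew}
L(w,r)=\big(\p_tw+\dv(bw)-\cG r,\ D_tr+\fa w\big).
\end{equation}
This change preserves $\|\cdot\|_{(M)}$ up to constants. Indeed, by the chain rule and duality it preserves $\|\jb D^jr\|_{k,M}$ for $j=0,1$ and $\|\jb D^jw\|_{k,M}$ for $j=-1,0$, and real interpolation applies. From now on $c=(\nabla\bX,\fa)$ and $\omega(c,\xi)=\sqrt{\fa\Lambda}$.

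\subsubsection{Crude bounds}
By \eqref{L2ell} and the spectral localization of $\psi$, we have $\|Bw\|_{j,M}\les M^{-\delta/2}\|\psi\|_{j,M}$ for $j=k-C$. So \eqref{scheme} and Gronwall's lemma bound $\|\psi\|_{j,M}$. The equation for $W^M$ then bounds $\p_tW^M$, and hence $\p_t\eta$, by $M^C$. The same Gronwall argument bounds $\p_t\psi$.

Consequently each quantity used below that is built from $\bu^M$, $\p_t\bu^M$, $X^M$ and their $\tau$-derivatives is $O_M(M^C)$, and its derivatives of every order $\alpha$ are $\les M^C(M^+)^{|\alpha|}$. If such a quantity $f$ is $O_M(\w)$, where $\w\gtrsim M^{-C}$ is a weight, then
\begin{equation}\label{raise}
|\p^\alpha f|\les M^{|\alpha|+\eps}\w\qquad(|\alpha|\le k+10).
\end{equation}
To see this, split $f$ at frequency $M^{1+2\eps_1}$. The high part is $O(M^{-\infty})$. On the low part the $C+10$ additional derivatives lose only $M^{2(C+10)\eps_1}$.

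\subsubsection{The envelope}
Put $\hat W^M=M^{s_c+\frac34+\delta}W^M$, written in the new coordinates of level $M$. Let $\fe_M=M^{-\delta}$ for $M\le N_0$, and for $M>N_0$ let
\begin{equation}\label{fe}
\fe_M^2=M^{-\frac12-2\delta}\Big(1+\sum_\nu\jb{\nu/M}^{-1/\eps}\nu^{\frac12}\,\jb{\nu\,\cdot}^{\eps-d}*|\hat W^M_{[\nu]}|^2\Big).
\end{equation}
Then $\fe_M^2$ is a weight and $M^{-\frac14-\delta}\le\fe_M\les M^{-\delta}$. Since $|f_\nu|^2\les\nu^d\jb{\nu\,\cdot}^{\eps-d}*|f_\nu|^2$, we have $W^M=O_M(\fe_M)$. At level $N$ we use the envelope and the weight
\begin{gather}
e_\lambda^2=\lambda^{-\frac12-2\delta}+\int_{N_1}^N\min\Big\{\Big(\frac M\lambda\Big)^{1-2\eps},\Big(\frac M\lambda\Big)^{2\eps}\Big\}M^{2\eps}\fe_M^2\frac{dM}M,\label{env}\\
\cB^2=\sum_\lambda\lambda^{\frac12+\eps}e_\lambda^2\approx1+\int_{N_1}^NM^{\frac12+3\eps}\fe_M^2\frac{dM}M .\label{cB}
\end{gather}
Note that $\lambda^{1/4}e_\lambda\le\lambda^{-\eps/2}\cB$. We put $\rho_\nu=\jb{\nu/N}^{-k-3}$.

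\begin{prop}\label{struct}
The following hold at each level $N\in[N_0,N_*]$.

$(i)$ Condition \eqref{strip} holds with $3h/4$, and $a\ge3a_*/4$. Moreover $|\mathsf v|\les1$, $\nabla v=O_N(N^{1/2}e_N)$ and $\|\cP\|_{n,N}\les N^{1-n/2}$.

$(ii)$ $|\nabla\bX_\nu|\les\rho_\nu e_\nu$, \ $|\fa_\nu|+\nu^{1/2}|b_\nu|\les\rho_\nu e_\nu^2$, \ and \ $|\nabla b|+|D_t\fa|\les\cB^2$.

$(iii)$ There are functions $\Theta_\nu$ with spectrum in $|\zeta|\sim\nu$, vanishing for $\nu<\lambda_0$, such that
\begin{gather*}
|\Theta_\nu|\les\rho_\nu e_\nu,\qquad|(D_t+i\omega(c_{\ll\nu},D))\Theta_\nu|\les\rho_\nu\nu^{-\eps}\cB^2,\\
c_\nu=2\RE\Theta_\nu+O(\rho_\nu e_\nu^2),\qquad D_tc_{\ll\lambda}=2\RE\sum_{\nu\le\lambda/64}D_t\Theta_\nu+O(\cB^2).
\end{gather*}

$(iv)$ For $M\le N$, $|c^N-c^M|\les e_M$ and $|b^N-b^M|\les M^{-1}\cB^2$.
\end{prop}

\begin{proof}
We estimate $\tau$-derivatives at the levels $M\le N$ and integrate from the level $N_1$, where everything is smooth. Integrals of $\fe_M$ are bounded through \eqref{env} and Cauchy--Schwarz. Weights are carried between the two coordinate systems by $X^M$. A dot is the $\tau$-derivative at a fixed physical point, and $D_\tau f=\dot f+Y\cdot\nabla f$ is the derivative at fixed $(x,z)$.

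First, $D_\tau\bX=Y=O_M(\fe_M/M)$. Hence $\nabla\bX^M$ is controlled by $e$ and satisfies \eqref{smooth}, and so does $\nabla\eta^M$ in Eulerian coordinates. Lemma \ref{ell} thus applies in both systems. The $L^2$ norms in that lemma will be absorbed by means of $\mathfrak f:=M^{-1-\delta}\les e_M\fe_M$.

\emph{Step 1: velocity and pressure.} Suppose $\nabla v=O_M(M^{\frac12+\beta})$ with $\beta\ge0$, as is true for $\beta=C$. By \eqref{tW}, $\tilde W=O_M(M^\beta\fe_M)$, and $\|\tilde r\|_{H^{1/2}}$ is at most $M^{\beta-1/2}\mathfrak f$ up to logarithms. Hence
\[
D_\tau v=\nabla\cH\tilde r+Y\cdot\nabla v=O_M(M^{\beta-\frac12}\fe_M).
\]
Integration replaces $\beta$ by $\max(\beta-\delta,0)$. After finitely many steps we get $|v|\les1$, $\tilde W=O_M(\fe_M)$ and
\begin{equation}\label{vest}
\nabla v=O_M(M^{\frac12}e_M),\qquad D_\tau\mathsf v=\sk(\nabla\eta,D)\tilde r+O_M(M^{-\frac12}e_M\fe_M).
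\end{equation}

Let $\p_t^\circ$ denote differentiation along the vector field $\mathcal F$, and put $\Pi=(\p_t^\circ+v\cdot\nabla)P$. Both $P$ and $\Pi$ vanish on $\Sigma$. Euler's equation gives $\Delta P=-|\nabla v|^2$ and $\Delta\Pi=4\nabla v:\nabla^2P+2\operatorname{tr}(\nabla v)^3$. Since $v$ and $\dot v$ are harmonic gradients,
\begin{align*}
\Delta\dot P&=-2\dv(\nabla v\,\dot v),&\dot P|_\Sigma&=a\tilde w,\\
\Delta\dot\Pi&=\dv\big(4\nabla v\nabla\dot P+(4\nabla^2P+6(\nabla v)^2+|\nabla v|^2)\dot v\big),&\dot\Pi|_\Sigma&=-\tilde w\,\p_y\Pi .
\end{align*}
Each of $\dot P,\dot\Pi$ has the form $H+H'$, where $H$ is a variational harmonic function. For $\dot P$ we have $H'=-v\cdot\dot v$. For $\dot\Pi$, $H'$ is the variation of $-2v\cdot\nabla\p_t^\circ\phi-v\cdot\nabla v\,v-g\,v\cdot\mathbf j$. We apply Lemma \ref{ell} to $H+\chi H'$. If $\Delta H'=\dv F$, then
\[
\Delta(\chi H')=\dv(\chi F+H'\nabla\chi)+\nabla\chi\cdot(\nabla H'-F).
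\]
On the support of $\nabla\chi$, interior estimates for harmonic functions bound $H'$ in $H^1$ by the energies of the variations already treated. The $L^2$ norms of the data are therefore $\mathfrak f$ for $\dot P$ and $M^{1/2}\mathfrak f$ for $\dot\Pi$, up to logarithms and the factor $M^\beta$ below.

If $\nabla P=O_M(M^\beta)$, we obtain $D_\tau\nabla P=O_M(M^\beta\fe_M)$. Iterating as before gives $|\nabla P|\les1$ and $\nabla^2P=O_M(Me_M)$. Together with \eqref{comm}, this yields
\begin{equation}\label{Pest}
D_\tau\nabla P|_\Sigma=a\,\sk(\nabla\eta,D)\tilde w+O_M(e_M\fe_M).
\end{equation}
The flux in the equation for $\dot\Pi$ is now $O_M(M^{1/2}e_M\fe_M)$. The same iteration, starting from $\nabla\Pi=O_M(M^{\frac12+\beta})$, gives $\nabla\Pi=O_M(M^{1/2}e_M)$. One more step gives $D_\tau\nabla\Pi=O_M(M^{1/2}e_M\fe_M)$, whence
\begin{equation}\label{Piest}
|\nabla\Pi|\les\cB^2 .
\end{equation}

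This step is carried out at a fixed time. By Lemma \ref{data}, it applies at $t=0$ to all levels. So $\nabla P^M(0)$ converges uniformly to the pressure gradient of the datum, at the rate $M^{-\delta/2}$. Compare successively $\bu^0$, $\bu^{N_0}(0)$, $\bu^{N_0}(t)$ and $\bu^N(t)$. For $N_0$ large and $T$ small we obtain the first two assertions of $(i)$.

\emph{Step 2: the residual.} By \eqref{dP}, $\p_\tau\cP=-nS_M\cP+L(\tilde W-W)+\mathcal Q$. Every term of $\tilde W-W$ contains $1-S^+$, so the crude bounds give
\[
\|L(\tilde W-W)\|_{n,M}\les M^{C-\eps_1(k-n-C)}\le M^{-n}.
\]
By \eqref{L2ell} and \eqref{vest},
\[
\|\mathcal Q\|_{n,M}\les M^{-\delta/2}\|\cP\|_{n+2,M}\les M^{-\delta/4}\|\cP\|_{n,M}+M^{-n}.
\]
For $|\xi|\le M$ the symbol of $S_M$ is $1$, and for $|\xi|\ge M$ we have $\p_\tau\log\jb{\xi/M}^n\le-n/2$. Hence
\[
\p_\tau\|\cP\|_{n,M}\le(1-\tfrac n2)\|\cP\|_{n,M}+O(M^{-n}),
\]
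which completes the proof of $(i)$.

We also need bounds on many derivatives, namely
\begin{equation}\label{res}
\cP=O_M(M^{\frac12}e_M^2),\qquad L\tilde W=O_M(M^{\frac12}e_M\fe_M).
\end{equation}
These are clear for $M\le N_0$. For $M>N_0$,
\[
L\tilde W=-nS_M\cP+[L,S^+]W+L(0,[S^+,B]w).
\]
The first term is acceptable by $(i)$, and the second by \eqref{comm} and Lemma \ref{ell}. For the third, $[S^+,B]w=O_M(M^{-3/2}e_M\fe_M)$ and
\[
D_t[S^+,B]w=[S^+,D_tB]w+[S^+,B]D_tw+[[V\cdot\nabla,S^+],B]w .
\]
Here $D_tw=O_M(M^{-1/2}\fe_M)$, and $D_tB$ is given by \eqref{dyn}. Suppose that $\cP=O_M(M^{1/2}(M^\beta+e_M^2))$ with $\beta\ge-1$. We find that $L\tilde W$ and $\mathcal Q$ are $O_M(M^{1/2}(M^\beta+e_M)\fe_M)$. Integrate \eqref{dP} for derivatives of order at least three, and use $(i)$ for the others. This replaces $\beta$ by $\beta-\delta$. Starting from $\beta=C$, we reach $M^\beta\les e_M^2$, which proves \eqref{res}.

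\emph{Step 3: three cancellations.} We claim that
\begin{equation}\label{cancel}
M^{\frac12}D_\tau b,\qquad D_\tau\fa,\qquad D_\tau\nabla P|_\Sigma-(\fa\Lambda)(c^M,D)D_\tau\bX\qquad\text{are }O_M(e_M\fe_M).
\end{equation}
The definition of $b$ gives $D_\tau b\cdot\nabla X=D_\tau V-D_tY'$. By \eqref{dyn}, \eqref{res} and Lemma \ref{ell}, we have $D_t\nabla\eta=O_M(M^{1/2}e_M)$ and
\[
D_t\tilde w=\Lambda(\nabla\eta,D)\tilde r+O_M(M^{-\frac12}e_M\fe_M).
\]
So \eqref{comm} gives $D_tY=\sk(\nabla\eta,D)\tilde r$ with the same error. Comparison with \eqref{vest} proves the first claim.

Modulo $O_M(e_M\fe_M)$, \eqref{alg} gives $D_\tau J=J\dv Y'=-J\kappa(\nabla\eta,D)\tilde w$, and \eqref{Pest} gives $D_\tau a=-a\kappa(\nabla\eta,D)\tilde w$. This proves the second claim. With the same error, \eqref{comm} and Lemma \ref{ell}, used in both coordinate systems, give
\[
a\,\sk(\nabla\eta,D)\tilde w=a\Lambda(\nabla\eta,D)Y=aG(\eta)Y=\fa\,\cG D_\tau\bX=(\fa\Lambda)(c^M,D)D_\tau\bX .
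\]
This proves the third.

\emph{Step 4: summation.} By \eqref{raise} these bounds hold up to order $k+10$, with a loss $M^\eps$ that is allowed for in \eqref{env}. Since $\cP$ is the integral of \eqref{dP}, its bound in \eqref{res} holds to that order with no loss. Apply $\Delta_\nu$, gain $(M/\nu)^{k+9}$ when $M<\nu$, and integrate in $\tau$. This gives $(iv)$, the dyadic bounds in $(ii)$, and $|\mathsf v_\nu|\les\rho_\nu\nu^{-1/2}e_\nu$. In the third claim of \eqref{cancel} we may replace $c^M$ by $c^N_{\ll\nu}$, frozen at the output point, at the cost of a factor $e_M+e_\nu$. Thus
\[
\Delta_\nu(\nabla P|_\Sigma)=\omega^2(c_{\ll\nu},D)\bX_\nu+O(\rho_\nu e_\nu^2)\qquad(\nu\ge\lambda_0).
\]

Next, $(\p_t^\circ+v\cdot\nabla)\nabla P=\nabla\Pi-\nabla v\nabla P$ and $\dv V=-\p_yv\cdot(-\nabla\eta,1)$. Hence $D_ta=a\dv V-\p_y\Pi+O(1)$, the last term being due to $\cP$. Since $D_tJ=J(\dv V-\dv b)$, \eqref{Piest} completes the proof of $(ii)$.

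Finally, apply $\Delta_\nu$ to $D_t\bX=\mathsf v+p\mathbf j$ and to \eqref{dyn}. In $[\Delta_\nu,b\cdot\nabla]$ use $|\nabla b_{\ll\nu}|\les\nu^{1/2}e_\nu$ for the low frequencies of $b$. For the blocks $b_\mu$ with $\mu\gtrsim\nu$, use $(ii)$, $|\nabla\bX|\les1$ and $|\nabla S_\mu\mathsf v|\les\mu^{1/2}$. We get
\[
D_t\bX_\nu=\mathsf v_\nu+O(\rho_\nu\nu^{-\frac12}e_\nu^2),\qquad D_t\mathsf v_\nu=-\omega^2(c_{\ll\nu},D)\bX_\nu+O(\rho_\nu e_\nu^2).
\]
Also $D_t\nabla\bX_{\ll\lambda}=\nabla\mathsf v_{\ll\lambda}+O(\cB^2)$ and $D_t\fa_{\ll\lambda}=O(\cB^2)$. In particular
\begin{equation}\label{Dtc}
|D_tc_{\ll\lambda}|\les\lambda^{\frac12}e_\lambda+\cB^2 .
\end{equation}
By freezing and \eqref{poinc}, $(iii)$ holds with
\[
\Theta_\nu=\Big(\tfrac12\nabla\big(\bX_\nu+i\tilde\Delta_\nu\,\omega^{-1}(c_{\ll\nu},D)\mathsf v_\nu\big),\ 0\Big).\qedhere
\]
\end{proof}

\subsection{Symmetrization and normal form of the linearized system}
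Fix a level $N\in[N_0,N_*]$. For $W\in C^1([0,T],H^\infty)$, written in the coordinates of \eqref{Lnew}, set
\[
E_0=\|W(0)\|_{(N)}+\sup_t\|LW\|_{(N)},\quad E=E_0+\sup_t\|W\|_{(N)},\quad K=\sup_\lambda\|\cB W_{[\lambda]}\|_{L^2_{t,x}} .
\]
A function is \emph{negligible} if it has the form $\mathsf g+\mathsf g'$ with $\|\cB^{-1}\mathsf g\|_{L^2_{t,x}}\les K$ and $\|\mathsf g'\|_{L^\infty L^2}\les E_0$. By \eqref{map}, $\bO(\cB^2)W_{[\mu]}$ is negligible, and $\bO(1)$ operators preserve negligible functions.

Let $\Omega_\lambda$ be the self-adjoint part of $\omega(c_{\ll\lambda},D)$, the symbol being cut off to an annulus larger than all those used below. Put
\[
\sD=D_t+\tfrac12\dv b,\qquad\cL_\lambda^\pm=\sD\pm i\Omega_\lambda .
\]
These operators are form skew-adjoint. Let $\gamma=(\fa/\Lambda)^{1/4}$, and let $\chi_\lambda$ be a symbol of size $1$ supported in $\lambda/4\le|\xi|\le4\lambda$. We define
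\[
u_\lambda=\varpi_\lambda\chi_\lambda(D)\big(\gamma(c_{\ll\lambda},D)w_\lambda+i\gamma^{-1}(c_{\ll\lambda},D)r_\lambda\big).
\]
Unless stated otherwise $\chi_\lambda(D)=\tilde\Delta_\lambda$. Freezing then gives, for some $m$ of size $1$,
\begin{equation}\label{inv}
W_{[\lambda]}=\RE m(c_{\ll\lambda},D)u_\lambda+\bO(e_\lambda)W_{[\lambda]} .
\end{equation}
We write $u^+=u$ and $u^-=\bar u$, and likewise $\Theta^\pm$.

\begin{prop}\label{nf}
For $\lambda\ge\lambda_0$ there is $\tilde u_\lambda$, with spectrum in $|\xi|\sim\lambda$, such that $\cL^+_\lambda\tilde u_\lambda$ is negligible and
\[
\|\tilde u_\lambda-u_\lambda\|\les\lambda^{-\eps}\|W\|_{(N)},\qquad\|(\lambda^{\frac14}+\cB)(\tilde u_\lambda-u_\lambda)\|_{L^2_{t,x}}\les K .
\]
Moreover,
\begin{equation}\label{energy}
E\les E_0+K .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the operator $\cG$.} Let $f,f'$ have frequencies $\mu,\lambda$. Since harmonic extensions are orthogonal to $H^{1,0}$,
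\begin{equation}\label{DN}
\jb{\cG f,f'}=\iint A\nabla\sE_\mu f\cdot\nabla\overline{\sE_\lambda f'}\,dxdz-\int_\Omega\nabla\mathcal E_\mu f\cdot\nabla\overline{\mathcal E_\lambda f'} .
\end{equation}
The last term is bounded by
\begin{equation}\label{DNrem}
\min\Big(\frac{\varpi_\mu}{\varpi_\lambda},\frac{\varpi_\lambda}{\varpi_\mu}\Big)(\lambda\mu)^{\frac12}\|e_\mu f\|\,\|e_\lambda f'\| .
\end{equation}
Without the first factor this is \eqref{Rest}. If $\lambda\gg\max(\mu,N)$, write the term as $\iint\nabla\mathcal E_\mu f\cdot\overline{R_\lambda f'}$. In the first part of \eqref{Rdef}, $|A-A_{\ll\lambda}|\les e_\lambda/\varpi_\lambda$, by \eqref{smooth} with $M=N$ and $j=k+2$. The second part has frequency $\sim\lambda$, and we put $k$ tangential derivatives on $\nabla\mathcal E_\mu f$. This proves \eqref{DNrem}. As $\lambda^{1/4}e_\lambda\le\lambda^{-\eps/2}\cB$, these terms give negligible contributions, summable in $\mu$.

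For $\mu\sim\lambda$, Lemma \ref{freeze} applies for each $z$ to the first term of \eqref{DN}. The frozen symbols integrate to $\Lambda$, up to an exponentially small error.

For $\mu\ll\lambda$ we may replace $A$ by
\[
\tilde\Delta_\lambda A(c)=A'(c_{\ll\lambda})\tilde\Delta_\lambda c+O(e_\lambda^2/\varpi_\lambda).
\]
This formula follows by applying $\tilde\Delta_\lambda$ to the Taylor remainder at $c_{\ll\lambda}(x)$, and integrating by parts $k+1$ times if $\lambda>N$. After normalization the resulting operator has the prefactor $\mu^{3/4}\lambda^{-1/4}$. Freezing all its coefficients at $c_{\ll\lambda}$ costs $\mu^{3/4}\lambda^{-1/4}\rho_\lambda e_\lambda e_\mu\le(\mu/\lambda)^{1/2}\rho_\lambda\cB^2$. The case $\mu\gg\lambda$ is the adjoint one.

\emph{Step 2: the equation for $u_\lambda$.} By Proposition \ref{struct}$(ii)$, the terms of \eqref{Lnew} containing $b$ or $\fa$ couple $W_{[\mu]}$ to $W_{[\lambda]}$, for $\mu\not\sim\lambda$, by operators $\min(\mu/\lambda,\lambda/\mu)^{1/4}\bO(\cB^2)$. For $\mu\sim\lambda$, the commutators with $b\cdot\nabla$ are $\bO(\cB^2)$. The frozen symbols of the remaining terms cancel that of $\Omega_\lambda$, because $\gamma\Lambda=\omega/\gamma$ and $\fa/\gamma=\omega\gamma$. When $D_t$ falls on $\gamma^{\pm1}$ we obtain
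\[
\chi_\lambda(D)\big(D_tc_{\ll\lambda}\cdot(\p_c\log\gamma)(c_{\ll\lambda},D)\bar u_\lambda\big),
\]
with an error that is negligible by \eqref{Dtc}.

Now insert Proposition \ref{struct}$(iii)$ and \eqref{inv}, and freeze. Modulo negligible terms, $\cL_\lambda^+u_\lambda$ is a sum of terms $(\varpi_\lambda/\varpi_\mu)\sT u_\mu^\pm$ of four kinds. In the first three, $\sT=\Op_\lambda(m;\Theta_\nu^\pm)$, with $m$ at frequencies $(\nu,\mu)$ and supported in $\lambda/8\le|\zeta+\xi|\le8\lambda$.
\begin{enumerate}
\item[(a)] $\nu\les\mu\sim\lambda$, and $m$ has size $\nu\lambda^{-1/2}$.
\item[(b)] $\nu\les\mu\sim\lambda$, $m$ has size $\nu^{1/2}$, and $\sT$ acts on $\bar u_\mu$.
\item[(c)] $\mu\ll\nu\sim\lambda$, and $m$ has size $\mu^{3/4}\lambda^{-1/4}$.
\item[(d)] $\mu\gg\lambda$, and $\sT^*$ is of kind (c) with $\lambda,\mu$ exchanged.
\end{enumerate}
Couplings in which $\min(\lambda,\mu)$ is bounded are already negligible, because $\cB\gtrsim1$. Estimating the four kinds directly, we get
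\begin{equation}\label{lin}
\cL_\lambda^+u_\lambda=\mathsf h_\lambda+\text{negligible},\qquad\|\mathsf h_\lambda\|_{L^2_{t,x}}\les\lambda^{\frac14}K .
\end{equation}

\emph{Step 3: the correction.} Consider the resonance function
\[
\Phi=\iota_0\omega(c,\zeta+\xi)-\iota_1\omega(c,\zeta)-\iota_2\omega(c,\xi),\qquad\iota_j=\pm .
\]
If $p_1\le p_2\le p_3\le p_1+p_2$, then $\sqrt{p_1}+\sqrt{p_2}-\sqrt{p_3}\ge\frac12\sqrt{p_1}$. Since $\omega^2$ is a norm, $1/\Phi$ has size $\nu^{-1/2}$ in case (a) and $\mu^{-1/2}$ in case (c). In case (b) we have $\iota_0=-\iota_2$, and the size is $\lambda^{-1/2}$.

For $\sT=\Op_\lambda(m;\Theta_\nu^{\iota_1})$ put $\sS=\Op_\lambda(m/(i\Phi);\Theta_\nu^{\iota_1})$. Let $\vartheta=(\nu/\lambda)^\eps$ in cases (a), (b), and $\vartheta=\rho_\lambda(\mu/\lambda)^{1/4}$ in case (c). Then
\begin{equation}\label{hom}
\sS=\vartheta\,\bO(e_\lambda),\qquad\cL_\lambda^{\iota_0}\sS-\sS\cL_\mu^{\iota_2}=\sT+\vartheta\,\bO(\cB^2).
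\end{equation}
Indeed, we may assume that $\sS=F(c_{\ll\lambda})\,(m_1(D)\Theta_\nu^{\iota_1})\,m_2(D)$. We compute $[\sD,\sS]$ from \eqref{poinc}, \eqref{Dtc} and the equation for $\Theta_\nu$. We then freeze the three occurrences of $\omega$ at $c_{\ll\lambda}$, at the cost $\nu^{1/2}e_\nu+\mu^{1/2}e_\mu+\lambda^{1/2}e_\lambda\les\lambda^{1/2}e_\lambda$. With frozen coefficients the identity is exact. Taking adjoints in \eqref{hom} settles case (d).

Set $\tilde u_\lambda=u_\lambda-\tilde\Delta_\lambda\sum(\varpi_\lambda/\varpi_\mu)\sS u_\mu^\pm$. In all four cases
\[
\sS=\vartheta\max(\lambda,\mu)^{-\frac14}\bO(\cB),\qquad\sS=\vartheta\lambda^{-\eps}\bO(1),\qquad\sum\vartheta\,\varpi_\lambda/\varpi_\mu\les1 .
\]
This gives the bounds on $\tilde u_\lambda-u_\lambda$. By \eqref{lin} and \eqref{map}, it also shows that the terms $\sS\cL^\pm_\mu u^\pm_\mu$ have a negligible sum. The errors due to $\tilde\Delta_\lambda$ are negligible as well: $[\cL_\lambda^+,\tilde\Delta_\lambda]=\bO(\cB^2)+\lambda^{1/2}\bO(e_\lambda)$, and $(1-\tilde\Delta_\lambda)\sT$ vanishes for frozen coefficients. So $\cL_\lambda^+\tilde u_\lambda$ is negligible.

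Pairing this equation with $\tilde u_\lambda$ and using \eqref{inv} gives $\|W_{[\lambda]}\|\les E_0+K+\lambda^{-\eps}E$. For bounded $\lambda$, $\sD W_{[\lambda]}$ is negligible, and the same bound holds without the last term. This proves \eqref{energy}.
\end{proof}

It follows that
\begin{equation}\label{inv2}
W_{[\lambda]}=\RE m(c_{\ll\lambda},D)\tilde u_\lambda+W',\qquad\|W'\|_{L^2_{t,x}}\les\lambda^{-\frac14}K,\qquad|W'|\les\lambda^{\frac d2}E .
\end{equation}

\subsection{Bilinear estimates}
Our aim here is the following bound.

\begin{prop}\label{linear}
If $N_0$ is large and $T$ is small, then $E\les E_0$ at every level $N\in[N_0,N_*]$.
\end{prop}

Let $\mathcal K$ be the supremum over $M\in[N_0,N_*]$ of the quantity $K$ attached to $\hat W^M$ at level $M$. It is finite, since $\cB$ is bounded at each level. By \eqref{boot}, the quantity $E$ attached to $\hat W^M$ is $O(1)$. We put $\cN=K+(1+\mathcal K)E$.

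\subsubsection{A Morawetz inequality}
Let $F(t,x,x')$ be a function of two space variables, and let
\[
\mathbf L=\p_t+b\cdot\nabla_x+b'\cdot\nabla_{x'}+\tfrac12(\dv b+\dv b')+i\Omega+i\Omega' .
\]
Here $\Omega$ acts in $x$ at frequency $\lambda$, $\Omega'$ acts in $x'$ at frequency $\lambda'$, and $b'=b'(x')$. We consider two cases.
\begin{enumerate}
\item[(T)] $\lambda\ge\ell^2\lambda'$, $\sigma=\lambda'/\ell$, $\Omega=\Omega_\lambda$ and $\Omega'=\Omega_{\lambda'}$, possibly at different levels. We have $F=F_1+F_2$, where $|\xi'-\xi_0'|\les\sigma$ on the spectrum of $F_1$.
\item[(P)] $\lambda=\lambda'\gtrsim\ell\sigma$ and the levels agree. Both $\Omega$ and $\Omega'$ are $\Omega_\lambda$ with $c_{\ll\lambda}$ replaced by $c_{\ll\sigma}$. On the spectrum of $F$,
\begin{equation}\label{box}
|\xi-\xi_0|\les\lambda/\ell,\qquad|\xi-\xi'-(\xi_0-\xi_0')|\les\sigma,\qquad\text{where }|\xi_0-\xi_0'|\sim\ell\sigma .
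\end{equation}
\end{enumerate}
Put $\upsilon=\ell\sigma\lambda'^{-3/2}$ and $\sq=\sigma\jb{\sigma(x-x')}^{\eps-1}$.

\begin{lemm}\label{mor}
Let $\ell$ be large, $\sigma\ge\sigma_*(\ell)$ and $1\le\mu\le\sigma$. There is $\Psi(x,x')=O(\sigma^\eps)$, supported in $|x-x'|\le2/\mu$, such that
\begin{multline*}
\upsilon\int_0^T\|\sq^{\frac12}F\|^2dt\les\sigma^\eps(1+\upsilon\mu)\sup_t\|F\|^2\\
+\int_0^T\Big(|\jb{\Psi\mathbf LF,F}|+\jb{1_{|x-x'|\le2}|b-b'|\sq F,F}+\mathcal R\Big)dt .
\end{multline*}
Here $\mathcal R=\lambda'^{1/2}\|F_2\|^2$ in case (T), and $\mathcal R=\sigma^\eps\lambda^{1/2}\|(e_\sigma(x)+e_\sigma(x'))F\|^2$ in case (P).
\end{lemm}

\begin{proof}
Let $c^0=S_{\sigma_*}c^{N_0}|_{t=0}$. By Proposition \ref{struct}$(iv)$, all the coefficients involved are within $1/\ell$ of $c^0$ if $\sigma_*,N_0$ are large and $T$ is small. Put
\[
\mathbf v=-\nabla_\xi\omega(c^0(x'),\xi_0')\ \text{ in case (T)},\qquad\mathbf v=\nabla_\xi\omega(c^0(x),\xi_0)-\nabla_\xi\omega(c^0(x),\xi_0')\ \text{ in case (P)}.
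\]
The map $\xi\mapsto\xi|\xi|^{-3/2}$ is bi-Lipschitz on annuli, so $|\mathbf v|\approx\upsilon$. Take
\[
\Psi=\varphi_0(\mu(x-x'))\,\sq\,(x-x')\cdot\mathbf v/|\mathbf v| .
\]
Then
\[
\tfrac d{dt}\jb{\Psi F,F}=\jb{i[\Omega+\Omega',\Psi]F,F}+\jb{(b\cdot\nabla_x\Psi+b'\cdot\nabla_{x'}\Psi)F,F}+2\RE\jb{\Psi\mathbf LF,F}.
\]
Derivatives of $\mathbf v/|\mathbf v|$ contribute $O(\sigma^\eps\|F\|^2)$. Where $|x-x'|\ge1/\mu$ we have $\sq\les\sigma^\eps\mu$, so this region contributes $O(\sigma^\eps\upsilon\mu\|F\|^2)$ to the terms considered next.

Apply Taylor's formula to $\Psi$ in the kernel of the commutator. The main term is $\nabla_x\Psi\cdot\mathbf V$, where $\mathbf V$ is the difference of the operators with symbols $\nabla_\xi\omega$ associated with $\Omega$ and $\Omega'$. The error has relative size $\sigma/\lambda'$, plus $\lambda'^{-\eps}$ in case (T). It is therefore $O(\upsilon/\ell)\|\sq^{1/2}F\|^2$.

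In case (T), the symbol of $\mathbf V-\mathbf v$ is $O(\upsilon/\ell)$ on the spectrum of $F_1$. In case (P) the same holds on \eqref{box}, once $c_{\ll\sigma}(x')$ is replaced by $c_{\ll\sigma}(x)$. These symbols are smooth at scales $\gtrsim\sigma$, so they act on $L^2(\sq)$ with norm $O(\upsilon/\ell)$, uniformly in $\ell$. The contributions of $F_2$ and of the change of coefficient are, by Cauchy--Schwarz and \eqref{mod}, at most $(\upsilon/\ell)\|\sq^{1/2}F\|^2+O(\mathcal R)$.

Finally, for $|x-x'|\le1/\mu$ and constant $\mathbf v$ we have $\mathbf v\cdot\nabla_x\Psi\ge\eps|\mathbf v|\sq$. This absorbs the errors when $\ell$ is large.
\end{proof}

\subsubsection{Unequal frequencies}
For $N_0\le M\le N$ define
\[
I(M,\nu,\lambda)=\nu^{\frac12}\iint\big(\jb{\nu\,\cdot}^{\eps-d}*|\hat W^M_{[\nu]}|^2\big)|W_{[\lambda]}|^2\,dxdt .
\]

\begin{lemm}\label{trans}
If $\max(\lambda,\nu)\ge\ell^2\min(\lambda,\nu)$, then $I(M,\nu,\lambda)\les\nu^\eps\jb{\nu/M}\cN^2$.
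\end{lemm}

\begin{proof}
Let $\lambda'=\min(\lambda,\nu)$. We have
\[
I\les\lambda'^{\frac12}\iiint\jb{\lambda'(x-x')}^{\eps-1}|\hat W^M_{[\nu]}(x)|^2|W_{[\lambda]}(x')|^2\,dxdx'dt .
\]
This is immediate if $\nu<\lambda$. If $\lambda<\nu$, then $|W_{[\lambda]}|^2$ is dominated by its average at scale $1/\lambda$, and the corresponding average of $\jb{\nu x}^{\eps-d}$ is $\les(\lambda/\nu)^{d-\eps}\jb{\lambda x}^{\eps-d}$. The lemma follows at once for bounded $\lambda'$.

Otherwise, \eqref{inv2} allows us to replace the two factors by their normal forms. We cut the annulus $|\xi|\sim\lambda'$ into boundedly many cubes of side $\sigma=\lambda'/\ell$, and use Proposition \ref{nf} with the corresponding cut-offs $\chi_{\lambda'}$. Apply Lemma \ref{mor}(T), with $\mu=1$, to the tensor product. The source term and $\mathcal R$ contribute $O(\nu^\eps\cN^2)$, by Proposition \ref{nf}.

For the transport term, let $\cB_M\les\cB$ be the weight of level $M$, and let $x$ be the variable of $\hat W^M$. By \eqref{poinc} and Proposition \ref{struct}$(iv)$, for $|x-x'|\le2$,
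\[
|b^M(x)-b^N(x')|\,\sq\les\nu^\eps\cB_M^2(x)+(\nu^\eps+\nu/M)\cB^2(x').
\]
This gives the stated bound.
\end{proof}

\subsubsection{Comparable frequencies}
The value of $s_d$ is used only in the next lemma.

\begin{lemm}\label{L4}
For $\eps$ small, $\|W_{[\lambda]}\|_{L^4_{t,x}}^4\les\lambda^{d-\frac12+2\delta-10\eps}E^2\cN^2$.
\end{lemm}

\begin{proof}
We may assume that $\lambda$ is large. By \eqref{inv2}, it suffices to estimate in $L^2$ the trace on $\{x=x'\}$ of $F=\tilde u_\lambda(x)\tilde u_\lambda(x')$. The sign $\lessapprox$ allows a factor $\lambda^{O(\eps)}$, where the $O$ is absolute.

Let $\lambda^{-1/2}\le\theta_0\ll1$. By Bernstein's inequality, the part of $F$ where $|\xi-\xi'|\les\ell\theta_0\lambda$ contributes $(\theta_0\lambda)^dE^4$ to the squared norm. The rest is a sum, over dyadic $\sigma=\theta\lambda$ with $\theta_0\le\theta\les1/\ell$, of boundedly many pieces $QF$, where $Q$ is a smooth cut-off to a box \eqref{box}. By Bernstein's inequality in $x-x'$, the squared norm of the trace of $QF$ is $\les\sigma^{d-1}\|\sq^{1/2}QF\|^2$.

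Fix $1\le\mu\le\sigma$ and put
\[
\cB_*^2=\theta^{-\frac12}\cB^2+\theta^{-1}\sum_{\mu\le\nu\le\sigma}\nu^{\frac12}e_\nu^2 .
\]
Note that $\theta^{-1/2}\lambda^{1/2}e_\sigma^2\le\cB_*^2$. We use the notation $\bO$ in two variables as follows. A weight $\w$ stands for $\w(x)+\w(x')$. Averages may be taken in $x$, in $x'$, or in $x_-=(x-x')/2$ at fixed $x_+=(x+x')/2$. Then \eqref{map} remains true. All averages below are at distances $\les1/\sigma$, so the factor $\varrho=\jb{\mu x_-}$ passes through them. This factor is bounded on the support of $\Psi$.

\emph{Step 1: the transport commutator.} Let $\mathbf D=\mathbf L-i\Omega-i\Omega'$. We claim that
\begin{equation}\label{key}
[\mathbf D,Q]=\varrho\,\bO(\cB_*^2).
\end{equation}
The operator $Q$ is the product of a convolution in $x_-$ at scale $1/\sigma$ and of cut-offs in $D_x$ and $D_{x'}$ at scale $\lambda$. The latter are covered by \eqref{poinc}. Write
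\[
b(x)\cdot\nabla_x+b(x')\cdot\nabla_{x'}=b_+\cdot\nabla_{x_+}+b_-\cdot\nabla_{x_-},\qquad b_\pm=\tfrac12(b(x)\pm b(x')).
\]
The term $b_-\cdot\nabla_{x_-}$ is covered by \eqref{poinc} too. In the other term $\nabla_{x_+}$ costs $\lambda$, and we need the increment of $b_+$ when $x_-$ moves by $O(1/\sigma)$.
\begin{itemize}
\item The blocks $b_\nu$ with $\nu>\sigma$ contribute $\lambda\sigma^{-1/2}e_\sigma^2=\theta^{-1}\sigma^{1/2}e_\sigma^2$.
\item Each block with $\mu<\nu\le\sigma$ contributes $\theta^{-1}\nu^{1/2}e_\nu^2$.
\item For the remaining blocks we use $\nabla_{x_-}b_+=\frac12(\nabla b(x)-\nabla b(x'))$ and $\sum_{\nu\le\mu}|\nabla^2b_\nu|\les\mu^{3/2}e_\mu^2$. They contribute $\theta^{-1}\varrho\,\mu^{1/2}e_\mu^2$.
\end{itemize}
This proves \eqref{key}.

\emph{Step 2: a second normal form.} Let $\mathbf L$ be the operator of case (P), and let $\mathbf L^\lambda$ be the same operator with coefficient $c_{\ll\lambda}$. Expand around $c_{\ll\sigma}$ as in Lemma \ref{freeze}, and use Proposition \ref{struct}$(iii)$ and \eqref{key}. This gives
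\[
\mathbf LQ-Q\mathbf L^\lambda=\sum_{\nu\le\lambda/64}\sT_\nu+\varrho\,\bO(\cB_*^2).
\]
Up to exchanging $x$ and $x'$, $\sT_\nu$ is $\lambda^{1/2}\min(1,\nu/\sigma)$ times a rapidly convergent sum of operators
\[
F(c_{\ll\sigma}(x))\,(m_1(D)\Theta_\nu^\pm)(x)\,Q'\quad(\nu\le\sigma),\qquad F(c_{\ll\sigma}(x))\,Q'\,(m_1(D)\Theta_\nu^\pm)(x)\,m_2(D_x)\quad(\nu>\sigma).
\]
Here $Q'$ is of the same type as $Q$, and $m_1,m_2$ have size $1$ at frequencies $\nu,\lambda$.

Dividing by $\Phi$ would produce an operator that is not uniformly bounded. We therefore truncate the wave first:
\[
\Theta_\nu^*=\Theta_\nu+\tilde\Delta_\nu H,\qquad H=\Theta_\nu\big((1+|\Theta_\nu|^2/\theta)^{-\frac12}-1\big).
\]
We have $|H|\les\theta^{-1/2}|\Theta_\nu|^2$ and $|D_tH|\les\min(1,\theta^{-1/2}|\Theta_\nu|)|D_t\Theta_\nu|$. Hence
\begin{gather*}
|\Theta_\nu^*|\les\min(e_\nu,\theta^{\frac12}),\qquad|\Theta^*_\nu-\Theta_\nu|\les\theta^{-\frac12}e_\nu^2,\\
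|(D_t+i\omega(c_{\ll\nu},D))\Theta_\nu^*|\les\theta^{-\frac12}\nu^{\frac12}e_\nu^2+\cB^2 .
\end{gather*}
Let $\vartheta=\min(\nu/\sigma,\sigma/\nu)^\eps$. Replacing $\Theta_\nu$ by $\Theta_\nu^*$ in $\sT_\nu$ costs $\vartheta\,\bO(\cB_*^2)$. After this replacement, let $\sS_\nu$ be obtained by dividing the symbol by $i\Phi$, with $\iota_0=\iota_2=+$. It has the same form as $\sT_\nu$, with the prefactor $\theta^{-1/2}\min(\nu/\sigma,\sigma/\nu)^{1/2}$. Therefore
\[
\sS_\nu=\vartheta\,\bO(1),\qquad\sS_\nu=\vartheta\theta^{-\frac12}\bO(e_\sigma),\qquad\mathbf L\sS_\nu-\sS_\nu\mathbf L^\lambda=\sT_\nu+\vartheta\varrho\,\bO(\cB_*^2).
\]
The last identity is proved like \eqref{hom}. The errors are of three types.
\begin{itemize}
\item Freezing at $c_{\ll\sigma}$, and the first term of \eqref{Dtc}, cost $\lambda^{1/2}e_\sigma$. We combine this with the second bound on $\sS_\nu$.
\item The commutators with $\mathbf D$, and the second term of \eqref{Dtc}, cost $\varrho\cB_*^2$. We combine this with the first bound.
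\item The error in the equation for $\Theta^*_\nu$, multiplied by the prefactor, is $\les\vartheta\cB_*^2$.
\end{itemize}

Let $\tilde Q$ be a cut-off to a slightly larger box, and put $\tilde F=QF-\tilde Q\sum\sS_\nu F$. By freezing and \eqref{key}, the errors due to $\tilde Q$ are of the first two types. Thus
\[
\tilde F=\bO(1)F,\qquad\tilde F-QF=\theta^{-\frac12}\bO(e_\sigma)F,\qquad\mathbf L\tilde F=\bO(1)\mathbf L^\lambda F+\varrho\,\bO(\cB_*^2)F .
\]
The source $\mathbf L^\lambda F$ is a sum of two tensor products of $\tilde u_\lambda$ with a negligible function. Apply Lemma \ref{mor}(P) to $\tilde F$, with $\upsilon\approx\theta\lambda^{-1/2}$, and note that $\|\sq^{1/2}(\tilde F-QF)\|^2\les\lambda^{1/2}\|\cB_*F\|^2$. We obtain
\begin{equation}\label{QF}
\int_0^T\|\sq^{\frac12}QF\|^2dt\lessapprox\mu E^4+\theta^{-1}\lambda^{\frac12}E^2\big(\cN^2+\|\cB_*\tilde u_\lambda\|^2_{L^2_{t,x}}\big).
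\end{equation}

\emph{Step 3: the weight $\cB_*$.} We claim that
\begin{equation}\label{Bstar}
\|\cB_*\tilde u_\lambda\|_{L^2_{t,x}}^2\lessapprox(\theta^{-1}\mu^{-2\delta}+\theta^{-\frac12})\cN^2 .
\end{equation}
Let $\mu\le\nu'\le\sigma$. We must bound $\nu'^{1/2}\|e_{\nu'}\tilde u_\lambda\|_{L^2_{t,x}}^2$ by $(\mu^{-2\delta}+\theta^{1/2})\cN^2$. By Proposition \ref{nf}, we may replace $\tilde u_\lambda$ by $W_{[\lambda]}$ at the cost $\theta^{1/2}K^2$.

Insert \eqref{env}. The levels $M\ge\lambda^{1-\eps}$ contribute $\lessapprox\theta^{1/2}\cB^2$ to $\nu'^{1/2}e_{\nu'}^2$. For $M<\lambda^{1-\eps}$ we have
\[
M^{\frac12}\|\fe_MW_{[\lambda]}\|^2_{L^2_{t,x}}\lessapprox M^{-2\delta}\cN^2 .
\]
For $M\le N_0$ this holds because $T$ is small. For $M>N_0$, the terms $\nu\not\sim\lambda$ of \eqref{fe} are covered by Lemma \ref{trans}. For $\nu\sim\lambda$ we use $I\les\lambda^{1/2}E^2$ and $\jb{\nu/M}^{-1/\eps}\les\lambda^{-1}$. In $\nu'^{1/2}e_{\nu'}^2$ this bound is integrated against $\min(M/\nu',\nu'/M)^{1/2-2\eps}$. Since $2\delta<\frac12-2\eps$, the result is $\lessapprox\nu'^{-2\delta}\cN^2$, and \eqref{Bstar} follows.

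\emph{Step 4: choice of the parameters.} By \eqref{QF} and \eqref{Bstar},
\[
\|\tilde u_\lambda\|_{L^4_{t,x}}^4\lessapprox\lambda^{d-\frac12}E^2\cN^2\Big(\theta_0^d\lambda^{\frac12}+\sup_{\theta_0\le\theta\le1}\big(\theta^{d-1}\mu\lambda^{-\frac12}+\theta^{d-3}\mu^{-2\delta}+\theta^{d-\frac52}\big)\Big),
\]
where $\mu$ may depend on $\theta$. We need the bracket to be bounded by a power of $\lambda$ that is less than $2\delta$ and independent of $\eps$. Write $\theta_0=\lambda^{-\beta}$.

If $d\ge3$, take $\beta=\frac12$ and $\mu=1$. The bracket is bounded.

If $d=2$, take $\mu=\lambda\theta_0^2/\theta$. The exponents are $\frac12-2\beta$, $\beta(1+2\delta)-2\delta$ and $\beta/2$. So we need
\[
\frac14-\delta<\beta<\frac{4\delta}{1+2\delta}.
\]
Such a $\beta\le\frac12$ exists exactly when $8\delta^2+18\delta>1$, that is, when $\delta>\frac{\sqrt{89}-9}8=s_2-\frac32$.

If $d=1$, take $\mu=\lambda\theta_0$. The exponents are $\frac12-\beta$, $2\beta(1+\delta)-2\delta$ and $3\beta/2$. It suffices to have $\frac12-2\delta<\beta<\frac43\delta$, which is possible when $\delta>\frac3{20}$.
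\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
Let $\nu\sim\lambda$. The kernel $\jb{\nu x}^{\eps-d}$ has integral $O(\nu^{\eps-d})$ on the unit ball, and it is $O(\nu^{\eps-d})$ outside. H\"older's inequality and Lemma \ref{L4}, applied to $W$ and to $\hat W^M$, give $I(M,\nu,\lambda)\les\nu^{2\delta-9\eps}\cN^2$. Combining this with Lemma \ref{trans}, \eqref{fe} and \eqref{cB}, we find
\[
K^2\les(TN_0+N_0^{-\eps})\big(K+(1+\mathcal K)E\big)^2 .
\]
The first factor is as small as we please. Taking $W=\hat W^N$ and the supremum over $N$ gives $\mathcal K\le1$. For a general $W$, $K$ is then a small multiple of $E$, and \eqref{energy} gives $E\les E_0$.
\end{proof}

\subsection{End of the proof}\label{end}
Take $n\ge2s+C$. By Proposition \ref{linear}, Lemma \ref{data} and Proposition \ref{struct}$(i)$,
\begin{equation}\label{final}
\sup_t\big(\|W^N\|_{(N)}+\|LW^N\|_{(N)}\big)\les N^{-s'-\frac34}(\mathsf c_N+N^{-1}).
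\end{equation}
Take $s'=s$. Since $s>s_c+\delta$, this improves \eqref{boot} by a factor $2$ when $N_0$ is large. The strip and Taylor conditions were improved in Proposition \ref{struct}$(i)$. At the level $N_0$ all these conditions hold strictly if $T$ is small, and the crude bounds rule out blow-up of \eqref{scheme} at a finite level. By continuity in $\tau$, the family exists for all $N$ and satisfies \eqref{final}. All our choices were uniform on $\mathcal D$.

Fix $j\ge s+3$, with $k\ge j+C$. At fixed Eulerian $x$ we have $\p_\tau\mathsf v=\nabla\cH\tilde r+\tilde w\p_yv$. So \eqref{final}, \eqref{scheme}, \eqref{tW}, \eqref{L2ell} and Proposition \ref{struct}$(i)$ give
\[
N^{\frac12}\|\p_\tau\bu^N\|_{j,N}+\|\p_\tau(V^N,B^N)\|_{j,N}\les N^{-s'}(\mathsf c_N+N^{-1}).
\]
By Schur's lemma, $U^N$ converges in $C^0([0,T],Z^{s'})$ to a limit $U$, and
\begin{equation}\label{tail}
\|U-U^N\|_{C^0([0,T],Z^{s'})}\les\|1_{|D|\ge N/64}U^0\|_{Z^{s'}}+N^{-1}.
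\end{equation}
The variational problem depends continuously on $(\eta,\psi)\in W^{1,\infty}\times H^{1/2}$, and $\cP\to0$. Hence the limit solves \eqref{ww} with datum $\bu^0$, and $(V,B)$ is the trace of its velocity. The Taylor coefficients converge uniformly, by Step 1 of the proof of Proposition \ref{struct}. This proves assertion (1).

For fixed $N$, the map $\bu^0\mapsto U^N$ is continuous, because $\bu^N$ solves an ordinary differential equation that depends continuously on the datum. On a compact set of data, the right-hand side of \eqref{tail} with $s'=s$ tends to zero uniformly as $N\to\infty$. This proves (2).

Finally, \eqref{tail} at $t=0$ shows that the smooth data $S_N\bu^0$ converge to $\bu^0$ in $Z^s$, and they lie in $\mathcal D$ for large $N$. If $U^0\in Z^{s+1}$, then \eqref{tail} with $s'=s+1$ gives $U\in C^0([0,T],Z^{s+1})$. Since $s+1>1+\frac d2$, a solution in this class satisfying the strip and Taylor conditions is unique, by \cite[Theorem 1.2]{ABZ}. This proves (3) and completes the proof of Theorem \ref{main}.\qed

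\end{document}
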